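\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\renewcommand{\H}{\mathbb H}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Pin}{\mathrm{Pin}}
\newcommand{\h}{\mathfrak h}
\newcommand{\f}{\mathfrak f}
\newcommand{\w}{\wedge}
\DeclareMathOperator{\sign}{sign}

\title{\textbf{Hypercomplex structures on exotic Hopf manifolds}}
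\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Brieskorn and Van de Ven found complex structures on products of a circle with an exotic sphere. We show that such a product can be hypercomplex. We construct hypercomplex structures with HKT metrics on $S^1\times\Sigma$ for four pairwise non-diffeomorphic exotic $7$-spheres $\Sigma$, two of which are not $S^3$-bundles over $S^4$. Their Obata holonomy is $\Z\times\SL(2,\H)$. The examples come from two biquotients of $\SU(3)$, glued along an orbit of the $\mathfrak{su}(2)$ summand of the Joyce decomposition.
\end{abstract}

{\small\noindent 2020 \textbf{Mathematics Subject Classification:} 53C26, 53C29, 57R18, 57R60.\\
\textbf{Keywords:} Hypercomplex structure, exotic sphere, Obata connection, HKT, anti-self-dual orbifold.}

\tableofcontents

\section{Introduction}

A \emph{hypercomplex structure} on a manifold of dimension $4n$ consists of two anticommuting complex structures $I,J$, together with their product $K=IJ$. Exactly one torsion-free connection $\nabla$ makes them parallel \cite{Ob}. It is called the \emph{Obata connection}.

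The simplest compact examples that are not hyperk\"ahler are the quaternionic Hopf manifolds
\[
(\H^n\setminus\{0\})/\Z\cong S^1\times S^{4n-1}.
\]
Their complex counterparts have exotic companions. In 1968 Brieskorn and Van de Ven \cite{BV} found complex structures on $S^1\times\Sigma$, where $\Sigma$ is any odd-dimensional homotopy sphere bounding a parallelizable manifold. This paper concerns the quaternionic version of their theorem:
\begin{center}
\emph{Is there an exotic sphere $\Sigma$ such that $S^1\times\Sigma$ is hypercomplex?}
\end{center}
To our knowledge this has been open in every dimension $4n\ge8$. For $n=1$, Boyer's classification \cite{Bo} leaves no room for an example.

The usual constructions have not produced one. Those of \cite{BV} rely on hypersurface singularities, which have no evident quaternionic analogue. Joyce's homogeneous structures \cite{Joy} do not help, as no exotic sphere is homogeneous. A $3$-Sasakian structure on $\Sigma$ would suffice \cite{BGM2}. However, we know of none on an exotic sphere, although every homotopy $7$-sphere is Sasaki--Einstein \cite{BGK}.

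Oriented homotopy $7$-spheres are classified by the Eells--Kuiper invariant $\mu\in\frac1{28}\Z/\Z$ \cite{EK,KM}. Write $\Sigma_k$ for the one with $\mu=k/28$. If orientations are ignored, the exotic ones are $\Sigma_1,\dots,\Sigma_{14}$. We answer the question as follows.

\begin{introthm}\label{A}
For $k\in\{2,5,10,13\}$ the manifold $S^1\times\Sigma_k$ admits a hypercomplex structure with a compatible HKT metric. These four manifolds are homeomorphic to $S^1\times S^7$, but are diffeomorphic neither to it nor to each other.
\end{introthm}

The spheres $\Sigma_5$ and $\Sigma_{13}$ generate the group of homotopy $7$-spheres. The spheres $\Sigma_2$ and $\Sigma_5$ are not $S^3$-bundles over $S^4$ \cite{EK}. We do not decide the question for the other ten exotic $7$-spheres.

Our examples resemble Joyce manifolds, as described by Brienza, Fowdar, Gentili and Vezzoni \cite{BFGV}. The tangent space of such a manifold is a sum of layers $\h\oplus\f$. Here $\h\cong\R\oplus\mathfrak{su}(2)$ is the quaternionic span of a hyperholomorphic vector field $e_1$, and \cite[Lemma 3.4]{BFGV} shows that $-\nabla e_1$ is the projection onto the layer. For a single layer, as on $\SU(3)$, the proof makes no use of homogeneity. The leaf space of $\h$ for $\SU(3)$ is $\C\mathrm P^2$. By work of Salamon, Swann and Joyce \cite{Sa,Sw,Joy}, any anti-self-dual $4$-orbifold may take its place.

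The task is to find such an orbifold for which the frame bundle of $\Lambda^+$ is an exotic sphere. We use the connected sums
\begin{equation}\label{sum}
O_a=\big(\mathbb P(2,2,1)/\text{conj}\big)\ \#\ \big(\mathbb P(2a,16,17-2a)/\text{conj}\big),\qquad a=1,3,5,7,
\end{equation}
of weighted projective planes modulo complex conjugation. The sum is taken at points with isotropy $\Z_2\times\Z_2$, in such a way that a holomorphic involution on one side meets an antiholomorphic one on the other. This twist makes the frame bundle $2$-connected. The weights are chosen to kill its third homology group.

As in \cite{BFGV}, the field $e_1$ also gives access to the holonomy. Our second result shows that the examples are far from the standard Hopf manifolds, which are flat.

\begin{introthm}\label{B}
The structures in Theorem \ref{A} can be chosen so that the restricted holonomy group of $\nabla$ is $\SL(2,\H)$ and the full holonomy group is $\Z\times\SL(2,\H)$, with $\Z$ acting by dilations. In particular, they admit no compatible locally conformally hyperk\"ahler metric.
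\end{introthm}

Section \ref{S2} describes the layer over an orbifold and the two kinds of building blocks. Section \ref{S3} contains the hypercomplex computations and the gluing lemma. In Section \ref{S4} we identify the frame bundles of the orbifolds \eqref{sum} and prove Theorem \ref{A}. Theorem \ref{B} is proved in Section \ref{S5}.

\section{Preliminaries}\label{S2}

All $4$-orbifolds are compact, connected and oriented, unless we say otherwise. Their singularities need not be isolated. A metric is \emph{anti-self-dual} (ASD) if $W^+=0$, and $s$ denotes its scalar curvature.

\subsection{A Joyce layer over an orbifold}\label{layer}

Let $(O,g)$ be a Riemannian $4$-orbifold. Let $Y=Y(O)$ be the principal $\SO(3)$-bundle of triples of self-dual forms $\omega_i=g(I_i\cdot,\cdot)$, where $I_1,I_2,I_3$ satisfy the quaternionic relations. We call $O$ \emph{admissible} if all its isotropy groups act faithfully on $\Lambda^+$. Then $Y$ is a smooth $7$-manifold.

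The Levi-Civita connection gives $1$-forms $\theta_1,\theta_2,\theta_3$ and horizontal $2$-forms $F_1,F_2,F_3$ on $Y$ with
\begin{equation}\label{str}
d\omega_i=2(\theta_j\w\omega_k-\theta_k\w\omega_j),\qquad d\theta_i=2\theta_j\w\theta_k+F_i
\end{equation}
for $(i,j,k)$ cyclic. The first Pontryagin form of $\Lambda^+$ is $\pi^{-2}\sum F_i\w F_i$. If $g$ is ASD, the self-dual part of $F_i$ is \cite{AHS}
\begin{equation}\label{Fplus}
F_i^+=\tfrac{s}{24}\,\omega_i .
\end{equation}
If $g$ is also Einstein, then $F_i=F_i^+$.

Put $U=\R\times Y$, with coordinate $t$ on $\R$, and $\theta_0=dt$. Let $e_1,\dots,e_4$ be the vertical vector fields dual to $-\theta_0,\dots,-\theta_3$. Thus $e_1=-\partial_t$, and $[e_2,e_3]=2e_4$ cyclically in $e_2,e_3,e_4$. We have $TU=\h\oplus\f$, where $\h=\langle e_1,\dots,e_4\rangle$ and $\f$ is the horizontal bundle. Let $I,J,K$ act on $\f$ as $I_1,I_2,I_3$, and on $\h$ by Joyce's rule
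\[
Ie_1=e_2,\quad Ie_3=e_4,\quad Je_1=e_3,\quad Je_4=e_2,\quad Ke_1=e_4,\quad Ke_2=e_3 .
\]

A hyperhermitian metric is \emph{HKT} if its $(2,0)$-form $\Omega=\omega_J+i\omega_K$ satisfies $\partial\Omega=0$ with respect to $I$ \cite{GP}.

\subsection{Characteristic numbers and connected sums}\label{numbers}

Let $O$ be admissible. Its twistor space $Z=Y/\SO(2)$ is the bundle of the complex structures $I_1$. Let $\mathcal H$ be the pull-back of $TO$ to $Z$ with its tautological complex structure, and set $L=\Lambda^2_\C\mathcal H$ and $x=c_1(L)$. The vertical tangent bundle of $Z$ is identified with $L$, and we orient $Z$ by $TZ=\mathcal H\oplus L$. The manifold $Y$ is the circle bundle of $L^{-1}$.

An involution in an isotropy group of $O$ is not $-1$, so it fixes a surface $F$ in the orbifold chart. Over a point of $F$ it fixes two points of $Z$, namely the two complex structures preserving $TF$. Hence the twisted sectors of $Z$ defined by involutions form an orbifold curve $C$, which is the orientation double cover of the corresponding sectors of $O$. Along $C$ we have $\mathcal H=TF\oplus NF$. Define
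\[
\kappa(O)=\int_Op_1(\Lambda^+),\qquad \varrho(O)=\int_Op_1(TO),\qquad \iota(O)=\int_Cx=\int_C e(TF)+e(NF).
\]
Integrals over twisted sectors are weighted by the full local groups, including the elements that act trivially.

Let $Q_8=\{\pm1,\pm i,\pm j,\pm k\}$, and let $\Gamma=Q_8/\{\pm1\}\cong\Z_2\times\Z_2$ act on $\H$ by conjugation. Suppose that $X_1,X_2$ have points $x_1,x_2$ with oriented charts $u,u'$ modelled on $\H/\Gamma$. The connected sum $X_1\#X_2$ is defined by the $\Gamma$-equivariant identification $u'=\varepsilon u^{-1}$ of two annuli, where $\varepsilon>0$. It is admissible if $X_1$ and $X_2$ are.

Each of our three numbers is the integral of a local expression in an arbitrary metric. The orbifolds $X_1\sqcup X_2$ and $(X_1\#X_2)\sqcup S^4/\Gamma$ are assembled from the same four pieces. For $S^4/\Gamma$ we have $\kappa=4/4$ and $\varrho=0$, and each of the three fixed $2$-spheres contributes $2\cdot2/4$ to $\iota$. Therefore
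\begin{equation}\label{add}
(\kappa,\varrho,\iota)(X_1\#X_2)=(\kappa,\varrho,\iota)(X_1)+(\kappa,\varrho,\iota)(X_2)-(1,0,3).
\end{equation}

\subsection{Biquotients of \texorpdfstring{$\SU(3)$}{SU(3)}}\label{blocks}

Let $p=(p_1,p_2,p_3)$ be pairwise coprime odd positive integers. Set
\[
\sigma=p_1p_2+p_2p_3+p_3p_1,\qquad w_i=\tfrac12(p_j+p_k),\qquad
N=\Big\{q\in S^{11}\subset\H^3:\ \sum_l p_l\,\bar q_l\,i\,q_l=0\Big\}.
\]
The group $\Sp(1)$ acts on $N$ on the right, and $\lambda\in\mathrm U(1)$ acts by $q_l\mapsto\lambda^{p_l}q_l$. We use the following theorem of Boyer, Galicki and Mann \cite{BGM1}, which builds on \cite{GL}. The quotient $\mathcal S(p)=N/\mathrm U(1)$ is a simply connected $3$-Sasakian $7$-manifold, its Reeb fields generate the $\Sp(1)$-action, and $H^2(\mathcal S(p))=\Z$, $H^4(\mathcal S(p))=\Z_\sigma$.

Write $q=z+yj$ with $z,y\in\C^3$. The equations of $N$ say that $z$ and $y$ are orthogonal and of equal length for the form $\sum p_l|\cdot|^2$. After rescaling, $N=\SU(3)$ and $\Sp(1)$ is the standard $\SU(2)$. For $p=(1,1,1)$ the circle is generated by the summand $\mathfrak b$ of the Joyce decomposition $\mathfrak{su}(3)=\mathfrak b\oplus\mathfrak{su}(2)\oplus\f$. In general it is a two-sided tilt of that circle.

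Left multiplication by $j$ extends the circle action to an action of $\Pin(2)=\mathrm U(1)\cup j\mathrm U(1)$. This action is free, because the elements of $j\mathrm U(1)$ square to $-1$. It preserves the $3$-Sasakian structure of $S^{11}$. So $N/\Pin(2)$ is $3$-Sasakian, and $-1\in\Sp(1)$ acts trivially on it. It follows that
\[
B(p)=\Pin(2)\backslash N/\Sp(1)
\]
is an admissible ASD Einstein orbifold with $s=48$, and that $Y(B(p))=N/\Pin(2)$.

The cross product $z\times y$ identifies $N/\Sp(1)$ with $S^5\subset\C^3$. The circle $\mathrm U(1)/\{\pm1\}$ acts there with weights $w$. The element $j$ sends $(z,y)$ to $(-\bar y,\bar z)$, so it acts on $S^5$ by conjugation. Thus
\[
B(p)=S^5/\mathrm O(2)=\mathbb P(w_1,w_2,w_3)/\text{conj}.
\]
For $a\in\{1,3,5,7\}$ put $m=8a(17-2a)$. We need the following blocks.
\[
\begin{array}{c|c|c|c|c}
 &p&w&w_1w_2w_3&\sigma\\ \hline
B_0&(1,1,3)&(2,2,1)&4&7\\
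B_a&(33-4a,\ 1,\ 4a-1)&(2a,\ 16,\ 17-2a)&4m&m-1
\end{array}
\]
In each of them $\gcd(w_1,w_2)=2$, and $w_3$ is prime to $w_1w_2$.

Take a point $[v_1:v_2:0]$ with $v_1,v_2$ real and non-zero. Its isotropy group is generated by conjugation and by the half-turn in $\SO(2)$. They act on the tangent space $\C^2$ by conjugation and by $\mathrm{diag}(1,-1)$, so the point is modelled on $\H/\Gamma$. The map $u\mapsto-\bar u$ commutes with $\Gamma$ and reverses orientation, and the cyclic permutation of $i,j,k$ normalises $\Gamma$. We may therefore choose oriented charts so that
\begin{equation}\label{twist}
\text{the half-turn is $[i]\in\Gamma$ in $B_0$, and is $[j]\in\Gamma$ in $B_a$.}
\end{equation}
With these charts we define $O_a=B_0\#B_a$ and $Y_a=Y(O_a)$.

\section{Technical Lemmas}\label{S3}

The first lemma is essentially known; see \cite{Sa,Joy,PPS} for the hypercomplex structure, \cite{PS} for HKT metrics and \cite{Ve} for the argument with the volume form. We include a short proof, which is local and hence valid over orbifolds.

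\begin{lem}\label{hcx}
Let $(O,g)$ be admissible and ASD.
\begin{enumerate}
\item The structure $(I,J,K)$ on $U$ is hypercomplex, and its holonomy lies in $\SL(2,\H)$.
\item Up to isomorphism, it depends only on the conformal class of $g$.
\item If $s>0$, then $\theta_0^2+\dots+\theta_3^2+\frac s{24}g$ is an HKT metric invariant under translations of $t$.
\end{enumerate}
\end{lem}
\begin{proof}
With respect to $I$, the forms $\phi=\theta_0+i\theta_1$ and $\psi=\theta_2+i\theta_3$ have type $(1,0)$, and $\omega=\omega_2+i\omega_3$ has type $(2,0)$. By \eqref{str},
\begin{equation}\label{dpsi}
d\psi=2i\theta_1\w\psi+F_2+iF_3,\qquad d\omega=2i\theta_1\w\omega-2i\psi\w\omega_1 .
\end{equation}
By \eqref{Fplus} we have $(F_2+iF_3)\w\omega=0$. Hence $d(\psi\w\omega)=4i\theta_1\w\psi\w\omega$, and
\[
\Psi:=e^{4t}\phi\w\psi\w\omega=\tfrac14\,d(e^{4t}\psi\w\omega).
\]
So $\Psi$ is a closed nowhere vanishing $(4,0)$-form, and $I$ is integrable. The same holds for $J$ and $K$ by symmetry.

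The form $2\Psi$ is the square of $e^{2t}(\phi\w\psi+\omega)$, which is the $(2,0)$-form of a hyperhermitian metric. Thus $J\Psi=\bar\Psi$, and $\nabla\Psi=\eta\otimes\Psi$ with $\eta$ real. Now $0=d\Psi=\eta\w\Psi$ gives $\eta^{0,1}=0$, so $\eta=0$. This proves (1).

Replacing $g$ by $e^{2f}g$ multiplies each $\omega_i$ by $e^{2f}$ and changes $\psi$ by a horizontal form $\xi$. The $(1,2)$-part of the second equation in \eqref{dpsi} gives $\xi^{0,1}\w\omega_1=0$, so $\xi^{0,1}=0$. Hence $\psi\w\omega$ is multiplied by $e^{2f}$. The substitution $t\mapsto t-f/2$ restores $\Psi$ and its two cyclic analogues. These forms determine $I,J,K$, which proves (2).

For (3), equations \eqref{dpsi} and \eqref{Fplus} give $\Omega=\phi\w\psi+\frac s{24}\omega=\partial\psi$.
\end{proof}

Next we carry \cite[Lemma 3.4]{BFGV} over to this setting.

\begin{lem}\label{euler}
In the situation of Lemma \ref{hcx}, $\nabla e_1=-\mathrm{Id}$.
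\end{lem}
\begin{proof}
Soldatenkov's formula for the Obata connection \cite[(2.5)]{Sol} reads
\[
2\nabla_Xe_1=[X,e_1]+I[IX,e_1]-J[X,e_3]+K[IX,e_3].
\]
The first two terms cancel, since $e_1$ preserves $I$. The last two equal $-K(\mathcal L_{e_3}I)X$. The flow of $e_3$ preserves $\h$ and $\f$. On $\h$ the bracket relations give $\mathcal L_{e_3}I=-2K$. On $\f$ the same identity follows from $\mathcal L_{e_3}\omega_1=-2\omega_3$. Hence $\nabla_Xe_1=K^2X=-X$.
\end{proof}

We turn to ASD metrics. For a metric $g$ and a small trace-free symmetric tensor $h$, let $\mathcal W(h)$ be the tensor $W^+(g+h)$, transported to $S^2_0\Lambda^+_g$ by the isometry $(1+h)^{1/2}$. Let $D$ be the linearisation of $\mathcal W$ at $0$. It has order two, and its adjoint $D^*$ has injective symbol. If $g$ is ASD, then $D$ is conformally covariant and annihilates the trace-free Lie derivatives $(\mathcal L_Xg)_0$. One calls $g$ \emph{unobstructed} if $\ker D^*=0$; see \cite{GG} for a review. For manifolds the next lemma follows from \cite{It}.

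\begin{lem}\label{unob}
An ASD Einstein orbifold with $s>0$ is unobstructed.
\end{lem}
\begin{proof}
We use local spinors. For a section $\chi$ of $S^k_+\otimes\mathcal E$, put $\delta\chi=\nabla^A_{A'}\chi_{AB\dots}$. If $W^+=0$ and $\mathcal E$ has anti-self-dual curvature, the Weitzenb\"ock formula says that $\delta^*\delta$ is a positive multiple of $\nabla^*\nabla+\frac{k+2}{12}s$ (cf.\ \cite{Hi}). So $\delta$ is injective. This applies to trivial $\mathcal E$, and to $\mathcal E=S_-$ because the metric is Einstein.

Let $v$ be a section of $S^2_0\Lambda^+=S^4_+$, and consider $\delta\delta v=\nabla^B_{B'}\nabla^A_{A'}v_{ABCD}$. Its part skew in $A',B'$ is a contraction of $v$ with $W^+$, hence zero. For an Einstein metric its symmetric part is a multiple of $D^*v$. Thus $D^*v=0$ implies $\delta\delta v=0$, and so $v=0$.
\end{proof}

The gluing theorem for unobstructed ASD metrics is due to Donaldson--Friedman and Floer \cite{DF,Fl}. It was extended to isolated orbifold points in \cite{LS,KoS}; see also \cite{AV}. Our gluing points are not isolated singularities, so we give a proof. It follows the cylindrical method of \cite{Fl,KoS}.

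\begin{lem}\label{glue}
Let $(X_i,g_i)$, $i=1,2$, be unobstructed ASD orbifolds with $s>0$, and let $x_i\in X_i$ be modelled on $\H/\Gamma$. For all large $T$ there is an ASD conformal class $\mathbf c_T$ on $X_1\#X_2$ which contains a metric with $s>0$. As $T\to\infty$, suitable representatives of $\mathbf c_T$ converge to $g_1$ in $C^5$ on compact subsets of $X_1\setminus\{x_1\}$.
\end{lem}
\begin{proof}
Use normal coordinates $u$ at $x_i$. Extend $r=|u|$ to a smooth positive function on $X_i\setminus\{x_i\}$, and put $\tau_i=-\log r$ and $\hat g_i=r^{-2}g_i$. On the end, $\hat g_i$ differs from the cylinder $\R\times S^3/\Gamma$ by $O(e^{-2\tau_i})$, with all derivatives. Form the connected sum with $\varepsilon=e^{-2T}$, so that $\tau_1+\tau_2=2T$ on the neck. Interpolating between $\hat g_1$ and $\hat g_2$ on $|\tau_1-T|\le1$ gives a metric $g_T$. These metrics have uniformly bounded geometry in orbifold charts, and $W^+(g_T)=O(e^{-2T})$ in every Sobolev norm. We prove the estimate
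\begin{equation}\label{est}
\|v\|_{H^2}\le c\,\|D^*v\|_{L^2}
\end{equation}
first on the cylinder, then for $\hat g_i$, and then for $g_T$ with $c$ independent of $T$.

\emph{Step 1: the cylinder.} Take the Fourier transform in $\tau$. Ellipticity gives the estimate for large frequencies. So it suffices to exclude solutions $e^{i\nu\tau}v_0$ of $D^*v=0$ on $\R\times S^3$ with $\nu\in\R$. By conformal covariance, such a solution gives a solution $v$ on $\R^4\setminus\{0\}$ that is homogeneous of degree $-2-i\nu$. It is locally integrable on $\R^4$. The distribution $D^*v$ is supported at $0$ and has degree $-4-i\nu$. Hence it is the Dirac measure times a constant trace-free symmetric tensor $A$. Testing against $(\mathcal L_Xg)_0$, for compactly supported $X$, gives $A=0$. By elliptic regularity $v$ is smooth at $0$, so $v=0$.

\emph{Step 2: the metrics $\hat g_i$.} By Step 1 and interior estimates, \eqref{est} holds up to the $L^2$ norm of $v$ on a compact set. By Rellich's lemma it suffices to show that an $L^2$ solution of $D^*v=0$ vanishes. Let $v'$ be a smooth section supported away from $x_i$. As $g_i$ is unobstructed, conformal covariance gives $v'=Dh$, where $h$ is an endomorphism that is smooth on all of $X_i$. Then $h$ is bounded with all derivatives for $\hat g_i$. Cut $h$ off on $l\le\tau_i\le l+1$ and integrate by parts. For large $l$ this gives
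\[
|\langle v,v'\rangle|\le c\,\|v\|_{L^2(l\le\tau_i\le l+1)},
\]
and the right side tends to $0$. Hence $v=0$.

\emph{Step 3: the metrics $g_T$.} Choose $\beta_1,\beta_2$ with $\beta_1^2+\beta_2^2=1$, with $\beta_i$ supported in $\tau_i\le3T/2$, and with first and second derivatives $O(1/T)$. On the support of $\beta_i$ we have $g_T-\hat g_i=O(e^{-T})$. Applying Step 2 to $\beta_iv$ yields
\[
\|v\|_{H^2}\le c\,\|D^*v\|_{L^2}+O(1/T)\,\|v\|_{H^2}.
\]
This proves \eqref{est} for large $T$.

\emph{Step 4: the nonlinear equation.} By \eqref{est} and local elliptic estimates, the self-adjoint operator $DD^*\colon H^{10}\to H^6$ has an inverse bounded independently of $T$. Write $\mathcal W(h)=W^+(g_T)+Dh+\mathcal Q(h)$. Since $H^6$ is an algebra, for small $h,h'$ we have
\[
\|\mathcal Q(h)-\mathcal Q(h')\|_{H^6}\le c\,(\|h\|_{H^8}+\|h'\|_{H^8})\,\|h-h'\|_{H^8},
\]
uniformly in $T$. The contraction principle solves $\mathcal W(D^*v)=0$ with $\|v\|_{H^{10}}=O(e^{-2T})$. This equation is elliptic in $v$, so $v$ is smooth. The metric $g_T+D^*v$ is ASD, and $D^*v\to0$ in $C^5$. Let $\mathbf c_T$ be its conformal class.

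\emph{Step 5: scalar curvature.} Let $\mathbf q_g(f)=\int 6|df|^2+sf^2$. For $f$ compactly supported in $X_i\setminus\{x_i\}$, conformal invariance and Hardy's inequality give
\[
\mathbf q_{\hat g_i}(f)=\mathbf q_{g_i}(f/r)\ge c\int r^{-4}f^2\,dV_{g_i}=c\,\|f\|^2_{L^2(\hat g_i)},\qquad c>0 .
\]
Since $\hat g_i$ has bounded scalar curvature, $\mathbf q_{\hat g_i}$ also dominates the square of the $H^1$ norm. We have $\mathbf q(f)=\sum_i\mathbf q(\beta_if)-6\sum_i\int|d\beta_i|^2f^2$. So for large $T$ the form $\mathbf q$ of $g_T+D^*v$ is positive definite. Rescaling by the square of its first eigenfunction gives a metric with $s>0$.
\end{proof}

\section{Exotic Hopf manifolds}\label{S4}

We now show that $Y_a$ is a homotopy sphere and compute its Eells--Kuiper invariant. Homology has integer coefficients unless indicated.

\subsection{Invariants of the blocks}

\begin{lem}\label{blockinv}
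Let $B$ be $B_0$ or $B_a$, and let $Y=Y(B)$. Then $\pi_1(Y)=\Z_2$, $H_2(Y)=0$ and $H_3(Y)=\Z_\sigma$. The orientation of $B$ is opposite to the complex one, and
\[
\kappa(B)=\frac{\sigma}{2w_1w_2w_3},\qquad \varrho(B)=-\frac{w_1^2+w_2^2+w_3^2}{2w_1w_2w_3},\qquad \iota(B)=2+\frac{w_1+w_2-w_3}{w_1w_2}.
\]
\end{lem}
\begin{proof}
The classifying space of $\Pin(2)$ is an $\R\mathrm P^2$-bundle over $\H\mathrm P^\infty$. So its groups $H_2$ and $H_3$ vanish, and the inclusion $\mathrm U(1)\subset\Pin(2)$ induces an isomorphism on $H_4$ of the classifying spaces. Since $N=\SU(3)$ is $2$-connected, we get $\pi_1(Y)=\Z_2$ and $H_2(Y)=0$. The group $\Pin(2)$ acts trivially on $H_3(N)$, which is generated by an $\Sp(1)$-orbit. Hence for both $G=\mathrm U(1)$ and $G=\Pin(2)$, the group $H_3(N/G)$ is the cokernel of the transgression $H_4(\mathrm BG)\to H_3(N)$. Thus $H_3(Y)=H_3(\mathcal S(p))=\Z_\sigma$.

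Let $\xi=c_1(\mathcal O(1))$ on $\mathbb P(w)$. In the complex orientation $\int\xi^2=1/(w_1w_2w_3)$, and the Pontryagin class of $\mathbb P(w)$ is $\sum w_l^2\,\xi^2$. The vectors $z,y$ span an equivariant $\SU(2)$-subbundle of $\C^3$, on which the circle has weights $p$. The equivariant Chern roots of $\C^3$ are $p_l\xi/2$, so this subbundle has $c_2=\sigma\xi^2/4$. Its adjoint bundle $\Lambda^+$ therefore has Pontryagin class $-\sigma\xi^2$. But $\kappa(B)>0$, since $F_i=2\omega_i$. This determines the orientation. Dividing by $2$ gives $\kappa$ and $\varrho$.

There are two conjugacy classes of involutions in $\mathrm O(2)$. Conjugation fixes $S^2\subset S^5$ and has a centraliser of order $4$. Multiplication by $i$ identifies $TF$ with $NF$, and it respects their orientations because $B$ has the non-complex orientation. This sector contributes $2\cdot(2+2)/4=2$ to $\iota$. The half-turn gives the sector $\mathbb P(w_1,w_2)$ of $Z$. There $TF=\mathcal O(w_1+w_2)$, $NF=\mathcal O(-w_3)$ and $\int\xi=1/(w_1w_2)$.
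\end{proof}

For $B_a$ we have $\sum w_l^2=545-m/2$. Lemma \ref{blockinv} and \eqref{add} now give
\begin{equation}\label{values}
\kappa(O_a)=\frac78+\frac{m-1}{8m}-1=-\frac1{8m},\qquad \frac{\varrho(O_a)}{\kappa(O_a)}=\frac{17m}2+545,\qquad \iota(O_a)=\frac{60a-1}{32a}.
\end{equation}

\subsection{The homotopy type of \texorpdfstring{$Y_a$}{Ya}}

\begin{prop}\label{sphere}
The manifold $Y_a$ is a homotopy sphere.
\end{prop}
\begin{proof}
Put $X_1=B_0$ and $X_2=B_a$, and write $\kappa_i,\sigma_i$ for their invariants. The fibre of $Y(X_i)$ over $x_i$ is $R=Q_8\backslash S^3$. Let $M_i$ be the complement of an open tubular neighbourhood of this fibre. Then $Y_a=M_1\cup_HM_2$, where $H$ is the part of $Y_a$ over the cross-section of the neck.

We first describe $H$. Over a point $u$ of the first chart, a frame is given by left multiplication by $\gamma i\bar\gamma,\gamma j\bar\gamma,\gamma k\bar\gamma$, with $\gamma\in S^3$. An element $q\in Q_8$ acts by $(u,\gamma)\mapsto(qu\bar q,q\gamma)$. Rescale the cross-section to $|u|=1$. The differential of the inversion is then $v\mapsto-\bar uv\bar u$, so in the second chart the frame is $\gamma'=\bar u\gamma$. In the coordinates $(\gamma,\gamma')$ we obtain
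\[
H=Q_8\backslash(S^3\times S^3)\cong R\times S^3 ,
\]
with the diagonal action. The two projections $H\to R$ are those of the two normal sphere bundles.

The fibre $R$ has codimension $4$, so $\pi_1(M_i)=\Z_2$ and $H_2(M_i)=0$. The double cover of $Y(X_i)$ is induced by $\mathbb P(w)\to X_i$. Hence the kernel of $\pi_1(H)=Q_8\to\pi_1(M_i)$ is the preimage of the group generated by the half-turn. By \eqref{twist}, the two kernels are $\langle i\rangle$ and $\langle j\rangle$. Van Kampen's theorem gives $\pi_1(Y_a)=1$. Moreover $H_1(H)\to H_1(M_1)\oplus H_1(M_2)$ is an isomorphism, and $H_2(H)=0$. The Mayer--Vietoris sequence then gives $H_2(Y_a)=0$ and
\[
H_3(Y_a)=\operatorname{coker}\big(H_3(H)\to H_3(M_1)\oplus H_3(M_2)\big).
\]

Let $\nu\in H_3(H)$ be the class of the diagonal $\gamma=\gamma'$, which is the fibre over $u=1$. Let $b_i$ be the class of a fibre of the $i$-th projection. The degrees of the two projections on $\nu,b_1,b_2$ are $(1,1)$, $(0,8)$ and $(8,0)$. The classes $\nu,b_1$ form a basis of $H_3(H)$, and $b_1+b_2=8\nu$. By the Thom isomorphism and Lemma \ref{blockinv}, $b_i$ generates an infinite cyclic subgroup of index $\sigma_i$ in $H_3(M_i)$. We claim that
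\begin{equation}\label{link}
b_i=8\kappa_i\,\nu\quad\text{in }H_3(M_i;\R)\cong\R .
\end{equation}

To see this, choose a connection on $Y(X_i)$ which is the product connection over the chart. Outside a ball in the chart, write its Pontryagin form as $d\beta$. Subtracting the pull-back of $\beta$ from the Chern--Simons form gives a closed $3$-form on $M_i$. Its period on $\nu$ comes from the Chern--Simons form alone, and is a universal non-zero constant. Its period on $b_i$ comes from $\beta$ alone, and by Stokes' theorem is a universal multiple of $\kappa_i$. So $b_i=c\,\kappa_i\nu$ for a universal constant $c$. To find $c$, replace $X_1$ by $S^4/\Gamma$. Then $\kappa_1=1$ and $b_2$ bounds in $M_1$, so $c=8$.

By \eqref{link}, the images of $\nu$ and $b_1=8\nu-b_2$ have coordinates
\[
\Big(\frac1{8\kappa_1},\frac1{8\kappa_2}\Big)\qquad\text{and}\qquad\Big(1,\frac1{\kappa_2}-1\Big)
\]
with respect to $(b_1,0)$ and $(0,b_2)$. The latter two classes span a subgroup of index $\sigma_1\sigma_2$. Since $\sigma_1/\kappa_1=8$ and $\sigma_2/\kappa_2=8m$, taking the determinant gives
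\[
|H_3(Y_a)|=\sigma_1\sigma_2\,\frac{|\kappa_1+\kappa_2-1|}{8\kappa_1\kappa_2}=8m\,|\kappa(O_a)|=1 .
\]
Thus $Y_a$ is a closed $3$-connected $7$-manifold.
\end{proof}

\subsection{The Eells--Kuiper invariant}

If a homotopy $7$-sphere bounds a spin manifold $V$, then
\[
\mu=\frac{p_1^2[V]}{896}-\frac{\sign V}{224}\mod 1 .
\]
We compute this from an almost complex orbifold bounded by $Y_a$. The passage to spin$^c$ coboundaries follows Kreck and Stolz \cite{KrS}. Formulas for $\mu$ of other Seifert fibrations, also involving Dedekind sums, were found in \cite{Go,GKS}.

For $n>2$ write $c_l=\cot(\pi l/n)$. Given weights $(\alpha,\beta)$, set
\[
A_0={\sum}'\big(1+c_{k(\alpha+\beta)}^2\big),\qquad A_1={\sum}'c_{k\alpha}c_{k\beta},\qquad A_2={\sum}'c_{k\alpha}c_{k\beta}c_{k(\alpha+\beta)}^2 ,
\]
where the sums run over $0<k<n$ with $2k\ne n$. Put
\[
\Delta(n;\alpha,\beta)=\frac{14(A_0-A_1)-15A_2}{n}.
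\]
This is unchanged if $\alpha$ and $\beta$ are swapped, or multiplied by a common unit modulo $n$.

\begin{prop}\label{EK}
Let $P=\frac{17m}2+547$, and let $w$ be the weights of $B_a$. For a suitable orientation of $Y_a$,
\begin{equation}\label{mu}
224\,\mu(Y_a)\equiv\frac{3P^2-14P+7}{48m}-1+14\,\iota(O_a)+\sum_{w_i>2}\Delta(w_i;w_j,-w_k)\pmod{224},
\end{equation}
where $\{i,j,k\}=\{1,2,3\}$.
\end{prop}
\begin{proof}
Let $E$ be the disc bundle of $L^{-1}$ over the twistor space $Z$ of $O_a$. It is an almost complex orbifold with boundary $Y_a$ and $TE=\mathcal H\oplus L\oplus L^{-1}$. Its singular points lie in $Z$.

By the Gysin sequence, $H^*(E;\Q)=\Q[x]/(x^4)$. The pull-back of $\Lambda^+$ is $\R\oplus L$, so $x^2=p_1(\Lambda^+)$ and $\int_Zx^3=2\kappa$. The Thom class of $E$ restricts to $-x$. Using \eqref{values} we find
\[
c_1(E)=x,\qquad p_1(E)=\Big(2+\frac\varrho\kappa\Big)x^2=Px^2,\qquad x^4[E]=-2\kappa=\frac1{4m},\qquad \sign E=1 .
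\]

Let $V$ be a spin manifold with boundary $Y_a$. As $Y_a$ is a homotopy sphere, the closed orbifold $\hat E=E\cup(-V)$ has a spin$^c$ structure which restricts to the given structures on $E$ and $V$. Its determinant class $c$ is $x$ on $E$ and $0$ on $V$. Kawasaki's index and signature theorems \cite{Ka1,Ka2} give
\[
\int_{\hat E}e^{c/2}\hat A+\epsilon_D\in\Z,\qquad \int_{\hat E}\mathscr L+\epsilon_S=\sign E-\sign V .
\]
Here $\epsilon_D$ and $\epsilon_S$ are the integrals, over the twisted sectors of $E$, of the fixed point terms in the holomorphic Lefschetz formula and in the $G$-signature formula. In degree $8$,
\[
e^{c/2}\hat A+\frac{\mathscr L}{224}=\frac{p_1^2}{896}-\frac{c^2p_1}{192}+\frac{c^4}{384}.
\]
Combining these identities gives
\[
224\,\mu(Y_a)\equiv\frac{3P^2-14P+7}{48m}-1+224\,\epsilon_D+\epsilon_S\pmod{224}.
\]

It remains to evaluate the twisted sectors. Along the curve $C$, the involution acts by $-1$ on the normal bundle $NF\oplus L\oplus L^{-1}$. Let $y_1,y_2,y_3$ be the Chern classes of these three line bundles. The contribution of $C$ to $\epsilon_D$ is
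\[
\int_C\mathrm{Td}(C)\prod_{l=1}^3\frac1{1+e^{-y_l}}=\frac1{16}\int_Cc_1(E)=\frac{\iota(O_a)}{16}.
\]
Its contribution to $\epsilon_S$ vanishes, since the integrand is divisible by $y_1y_2y_3$.

Isotropy elements of order greater than $2$ occur only at the coordinate points of $B_a$. Consider the $i$-th one, and suppose $n=w_i>2$. Its isotropy group is dihedral of order $2n$. The rotations fix two points of the twistor fibre, and the reflections exchange them. So we get one point of $E$ with isotropy $\Z_n$. Since the orientation is the non-complex one, the weights on $\mathcal H$ are $(\alpha,\beta)=(w_j,-w_k)$. The weights on $TE$ are $(\alpha,\beta,\alpha+\beta,-\alpha-\beta)$, and every element of order greater than $2$ has an isolated fixed point. Using $(1-e^{-2i\vartheta})^{-1}=\frac12(1-i\cot\vartheta)$, the contributions of these elements to $\epsilon_D$ and $\epsilon_S$ are
\[
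\frac1{16n}{\sum}'(1-c_{k\alpha}c_{k\beta})\big(1+c_{k(\alpha+\beta)}^2\big)=\frac{A_0-A_1-A_2}{16n}\qquad\text{and}\qquad-\frac{A_2}n .
\]
Together they contribute $\Delta(n;\alpha,\beta)$ to $224\,\epsilon_D+\epsilon_S$.
\end{proof}

\subsection{Proof of Theorem \ref{A}}

Table \ref{T1} lists the sums occurring in \eqref{mu}, with the weights simplified by units. In each case $\alpha+\beta$ is a unit, so $A_0=(n^2-1)/3$ for odd $n$ and $A_0=(n^2-4)/3$ for even $n$. The numbers $n^2A_1$ and $n^4A_2$ are Galois invariant algebraic integers. They are therefore integers, and the entries can be checked by direct numerical evaluation.

\begin{table}[ht]
\centering
\caption{Contributions of the coordinate points of $B_a$}\label{T1}
\smallskip
\begin{tabular}{|c|c|c|c|c|c|c|}
\hline
$a$&$n$&$(\alpha,\beta)$&$A_0$&$A_1$&$A_2$&$\Delta$\\ \hline
1&15&$(2,-1)$&$224/3$&$-70/3$&$-22022/45$&$26138/45$\\
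 &16&$(2,1)$&$84$&$28$&$36$&$61/4$\\ \hline
3&6&$(2,-1)$&$32/3$&$-4/3$&$-52/9$&$382/9$\\
 &11&$(1,1)$&$40$&$30$&$58$&$-730/11$\\
 &16&$(2,-1)$&$84$&$-28$&$-644$&$2807/4$\\ \hline
5&7&$(3,-2)$&$16$&$2$&$-2$&$226/7$\\
 &10&$(2,1)$&$32$&$8$&$-8/5$&$36$\\
 &16&$(3,-2)$&$84$&$-4$&$-188$&$1013/4$\\ \hline
7&3&$(1,1)$&$8/3$&$2/3$&$2/9$&$74/9$\\
 &14&$(3,-2)$&$64$&$4$&$-100$&$1170/7$\\
 &16&$(3,2)$&$84$&$4$&$-36$&$415/4$\\ \hline
\end{tabular}
\end{table}

\begin{ex}
We work out the case $a=1$, using $2c_kc_{2k}=c_k^2-1$. For $n=15$ the classical formulas give $\sum c_k^2=182/3$ and $\sum c_k^4=46774/45$. Hence
\[
A_1=-\tfrac12\sum(c_k^2-1)=-\tfrac{70}3,\qquad A_2=-\tfrac12\sum(c_k^4-c_k^2)=-\tfrac{22022}{45}.
\]
For $n=16$ we have ${\sum}'c_k^2=70$. In ${\sum}'c_k^2c_{3k}^2$ the six even terms equal $1$, and the eight odd terms add up to $136$. Hence $A_1=(70-14)/2=28$ and $A_2=(142-70)/2=36$.
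\end{ex}

Substituting into \eqref{mu} gives Table \ref{T2}. Each total is an integer divisible by $8$, as it must be for a homotopy sphere. This is an independent check on the computation.

\begin{table}[ht]
\centering
\caption{The Eells--Kuiper invariant of $Y_a$}\label{T2}
\smallskip
\begin{tabular}{|c|c|c|c|c|c|c|}
\hline
$a$&$m$&$P$&$(3P^2-14P+7)/48m$&$14\iota$&right side of \eqref{mu}&$28\mu$ mod $28$\\ \hline
1&120&1567&$918067/720$&$413/16$&1896&13\\
3&264&2791&$2916247/1584$&$1253/48$&2544&10\\
5&280&2927&$1069209/560$&$2093/80$&2256&2\\
7&168&1975&$1459279/1008$&$419/16$&1752&$-5$\\ \hline
\end{tabular}
\end{table}

\begin{proof}[Proof of Theorem \ref{A}]
By Proposition \ref{sphere} and Table \ref{T2}, the manifolds $Y_1,Y_3,Y_5,Y_7$ are diffeomorphic to $\Sigma_{13},\Sigma_{10},\Sigma_2,\Sigma_5$. By Lemmas \ref{unob} and \ref{glue}, each $O_a$ has an ASD metric with $s>0$. Lemma \ref{hcx} gives an HKT structure on $\R\times Y_a$ that is invariant under translations. It descends to $(\R/\Z)\times Y_a$.

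Homotopy $7$-spheres are homeomorphic to $S^7$. A diffeomorphism $S^1\times\Sigma\to S^1\times\Sigma'$ lifts to a diffeomorphism $\R\times\Sigma\to\R\times\Sigma'$. Then $\Sigma$ and $\Sigma'$ are $h$-cobordant, hence diffeomorphic. This proves the second statement.
\end{proof}

\begin{cor}
For every $n\ge2$ there are at least four pairwise non-diffeomorphic compact HKT manifolds which are homeomorphic, but not diffeomorphic, to $\mathbb T^{4n-7}\times S^7$.
\end{cor}
\begin{proof}
Take products with a flat hyperk\"ahler torus. Suppose $\mathbb T^l\times\Sigma$ and $\mathbb T^l\times\Sigma'$ are diffeomorphic. After composing with an automorphism of the torus, we may assume that the diffeomorphism induces the identity on $\pi_1$. Unwrapping one circle shows that $\mathbb T^{l-1}\times\Sigma$ and $\mathbb T^{l-1}\times\Sigma'$ are $h$-cobordant. They are diffeomorphic, because the Whitehead group of $\Z^{l-1}$ vanishes. By induction $\Sigma\cong\Sigma'$.
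\end{proof}

\section{Proof of Theorem \ref{B}}\label{S5}

We first use the field $e_1$ to rule out compact holonomy.

\begin{lem}\label{nometric}
Let $O$ be admissible and ASD. If $U$ has a $\nabla$-parallel hyperhermitian metric, then $\kappa(O)>0$.
\end{lem}
\begin{proof}
Let $G$ be such a metric, and put $f=G(e_1,e_1)$ and $\varpi=G(I\cdot,\cdot)$. By Lemma \ref{euler}, $\nabla e_1=-\mathrm{Id}$ and $\nabla e_2=-I$. Hence $df=-2e_1^\flat$ and $de_2^\flat=-2\varpi$. The form $\vartheta=-e_2^\flat/f$ then satisfies
\[
\vartheta(e_1)=0,\qquad\vartheta(e_2)=-1,\qquad d\vartheta=\frac2f\Big(\varpi-\frac1f\,e_1^\flat\w e_2^\flat\Big).
\]
So $d\vartheta$ is a semipositive $(1,1)$-form with kernel $\langle e_1,e_2\rangle$. It follows that $d\vartheta$ and $\vartheta-\theta_1$ descend to $Z$. Therefore
\[
0<\int_Z(d\vartheta)^3=\int_Z(d\theta_1)^3=6\int_Z\theta_2\w\theta_3\w F_1\w F_1 .
\]
The average of $F_1\w F_1$ over a twistor fibre is $\frac13\sum F_i\w F_i$. So the last integral is a positive multiple of $\kappa(O)$.
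\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Consider first $U_0=\R\times Y(B_0)$. Here $F_i=2\omega_i$, so $U_0$ is hyperk\"ahler, with K\"ahler forms $\frac12d(e^{2t}\theta_i)$. Its universal cover is the Riemannian cone over $\mathcal S(1,1,3)$, which is not a sphere. By Gallot's theorem \cite{Ga}, the cone over a complete manifold is flat or irreducible. Hence this cone is irreducible, and by Berger's classification its holonomy algebra is $\mathfrak{sp}(2)$.

By the Ambrose--Singer theorem, $\mathfrak{sp}(2)$ is spanned by ten curvature endomorphisms, transported to a base point along ten paths. The preimage of the gluing point has codimension $4$, so we may assume that the paths avoid it.

Now let $\mathfrak{hol}_T$ be the holonomy algebra of the structure on $U=\R\times Y_a$ defined by $\mathbf c_T$. By Lemma \ref{hcx}(2), we may compute it using the convergent representatives of Lemma \ref{glue}. The Obata connection and its curvature depend on at most three derivatives of the metric. So near the ten paths they converge to those of $U_0$. After conjugating by linear maps that tend to the identity, all the $\mathfrak{hol}_T$ lie in a fixed copy of $\mathfrak{sl}(2,\H)$, and they contain subspaces converging to $\mathfrak{sp}(2)$.

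Suppose that $\mathfrak{hol}_T\ne\mathfrak{sl}(2,\H)$ along a sequence $T\to\infty$. A subsequence converges in a Grassmannian to a proper subalgebra containing $\mathfrak{sp}(2)$. The module $\mathfrak{sl}(2,\H)/\mathfrak{sp}(2)$ is irreducible, so the limit is $\mathfrak{sp}(2)$. For large $T$ in the subsequence, the Killing form of $\mathfrak{hol}_T$ is then negative definite. Since $U$ is simply connected, its holonomy group is connected, and hence compact. It therefore preserves a hyperhermitian metric. This contradicts Lemma \ref{nometric}, because $\kappa(O_a)=-1/(8m)<0$.

So for all large $T$ the holonomy group of $U$ is $\SL(2,\H)$. Finally, Lemma \ref{euler} gives $\nabla_{\partial_t}X=X$ for every $t$-invariant vector field $X$. Parallel transport around the circle factor of $(\R/\Z)\times Y_a$ is therefore $e^{-1}\mathrm{Id}$. This loop generates the fundamental group, so the full holonomy group is $e^{\Z}\cdot\SL(2,\H)$. A locally conformally hyperk\"ahler metric would give a parallel metric on $U$, which we have excluded.
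\end{proof}

\begin{rmk}
Almost free $\SO(3)$-actions on exotic $7$-spheres were found by Grove and Ziller \cite{GZ}. What is new about the actions on $Y_a$ is that they are the actions on the frame bundles of ASD orbifolds. By Lemma \ref{nometric}, our hypercomplex structures do not come from $3$-Sasakian ones. The existence of a $3$-Sasakian exotic sphere is not settled here.
\end{rmk}

\end{document}
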